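\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Fi}{\mathbb F}
\newcommand{\F}{\mathrm F}
\newcommand{\E}{\mathbb E}
\newcommand{\wt}{\mathsf{wt}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\cor}{\mathsf{cor}}
\newcommand{\Var}{\mathsf{Var}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\CF}{\mathfrak C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\mP}{\mathsf P}
\newcommand{\mQ}{\mathsf Q}
\newcommand{\mS}{\mathsf S}
\newcommand{\mR}{\mathsf R}
\newcommand{\mJ}{\mathsf J}
\newcommand{\mK}{\mathsf K}
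\newcommand{\pe}{\mathrel{{+}{=}}}

\title{A Simple Bounded-Degree Swap Coboundary Expander\\ over Every Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $k\ge 6$ and $\lambda>0$ we construct a strongly explicit family of $k$-partite complexes of \emph{bounded degree} that are (i) $\lambda$-local spectral expanders, (ii) coboundary expanders over every group, and (iii) $r$-swap coboundary expanders over every group, with the \emph{absolute constant} $1/100$, for all $r\le k/6-1$. Hopkins and Ray obtained these three properties on $N$ vertices with degree $2^{O(\sqrt{\log N})}$ and swap expansion $\exp(-O(\sqrt r\log^2 r))$. The best swap bound in bounded degree was $r^{-O(1)}$, for restricted coefficient groups. A vertex of our complex is a chain of three subspaces of the algebra of $n\times n$ binary matrices.
\end{abstract}

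\tableofcontents

\section{Introduction}

Sparse complexes that expand both spectrally and topologically underlie recent low-soundness agreement tests and short PCPs \cite{DD24a,BM24,BMVY25}. Three properties are involved. Local spectral expansion asks that every link be an expander. Coboundary expansion over a group $\Gamma$ asks that a labeling of the edges by $\Gamma$ which is consistent on most triangles be close to one induced by vertex labels. Swap coboundary expansion asks the same of the complex whose vertices are the $r$-dimensional faces.

Known constructions give up either sparsity or generality of the coefficients. The bounded-degree complexes of \cite{CL25,DDL24,BLM24,OS25,DOV26} handle only certain groups, such as small symmetric groups. The projected flags complex of Hopkins and Ray \cite{HR26} handles every group and needs only linear algebra to define, but its degree is $2^{\Theta(\sqrt{\log N})}$. In all of these works the swap bound decays with $r$.

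The trade-off has a structural cause. A coboundary expander over every group is simply connected. A simply connected coset complex with local groups of bounded order yields a bounded presentation of the ambient group, and there are only finitely many such presentations. So the usual algebraic template cannot give an infinite family.

We remove both losses while still working with chains of subspaces. Our subspaces have bounded dimension and lie in a large matrix algebra. They grow by applying a few fixed operations, which leaves each vertex only boundedly many neighbors.

\begin{definition}[Closure]\label{def:closure}
Let $A=M_n(\Fi_2)$ with $n\ge2$, and let $T(z)$ be the matrix $z$ with its entries above the diagonal set to zero. The \emph{constants} are
\[
1,\quad \mP=E_{11},\quad \mQ=E_{nn},\quad \mS=\textstyle\sum_{i<n}E_{i+1,i},\quad \mR=\mS^{\top},\quad \mJ=\sum_{i,j}E_{ij},\quad \mK=T(\mJ).
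\]
The \emph{operations} are the constants (arity $0$), the map $T$ and the maps $z\mapsto \mathsf Cz\mathsf C'$ for constants $\mathsf C,\mathsf C'$ (arity $1$), and the matrix product (arity $2$). For a subspace $W\subseteq A$, let $W^+\supseteq W$ be the span of all values of operations on arguments from $W$.
\end{definition}

\begin{definition}[Closure Flags Complex]\label{def:complex}
Fix $k\ge6$ and $m\ge40$, and put $L=4k$ and $d=(2L+1)m$. A \emph{state} is a tuple $x\in\Omega=A^d$. Its coordinates, called \emph{registers}, form $2L+1$ consecutive \emph{blocks} of size $m$. Blocks with larger index are empty. Let $W_l(x)$ be the span of the entries in blocks $1,\dots,l$, and define $Z_1\subseteq\dots\subseteq Z_{3L}$ by
\[
Z_l=W_l\quad(l\le L),\qquad Z_l=W_l+Z_{l-L}^+\quad(L<l\le 3L).
\]
For a color $i\in[L]$ put $v_i(x)=(i,Z_i,Z_{i+L},Z_{i+2L})$. The \emph{closure flags complex} $\CF$ has top faces $\{v_1(x),\dots,v_L(x)\}$, weighted by taking $x$ uniform. We write $X$ for its projection to the $k$ colors $4,8,\dots,4k$.
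\end{definition}

Every entry of $x$ lies in $Z_{i+2L}$, which has dimension $O(d^4)$. Hence a vertex comes from at most $2^{O(d^5)}$ states, however large $n$ is. For fixed $d$ these states can be listed in time polynomial in $n$. Fixing $k,m$ and letting $n\to\infty$ therefore gives a strongly explicit bounded-degree family with $\Theta_d(2^{dn^2})$ vertices.

\subsection{Our Results}

Formal definitions of the expansion notions appear in Section~\ref{sec:prelim}. Below, $C$ denotes a large absolute constant.

\paragraph{Local Spectral Expansion.} The block size $m$ plays the role usually played by the size of the field.

\begin{theorem}[Spectral Expansion]\label{thm:spectral}
If $m\ge C\log k$, then $\CF$ and $X$ are $2^{-\Omega(m)}$-local spectral expanders.
\end{theorem}

\paragraph{Coboundary Expansion.} The colors discarded in passing to $X$ drive the analysis. For $\alpha\in\{1,2,3\}$ let $h_\alpha(x)=(v_i(x))_{i\equiv\alpha \bmod 4}$. Let $Y$ be the $3$-partite complex with triangles $\{h_1(x),h_2(x),h_3(x)\}$.

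\begin{theorem}[Coboundary Expansion of the Discarded Colors]\label{thm:hidden}
For every group $\Gamma$ and every $n$, we have $h^1(Y,\Gamma)\ge d^{-O(1)}$.
\end{theorem}

This is the core of the paper. A near-cocycle on $Y$ lets moves such as $x_1\pe x_2x_3$ act approximately on $\Omega\times\Gamma$. We show that the approximate translations of this action form an \emph{exact} algebra $B$, which maps to $A$ and obeys all short identities of $A$. The move $x_1\pe \mP x_2\mP$ fixes half of all states, and this forces one more property of $B$. A short computation with $T$ then gives $B\cong A$, which trivializes the action.

\paragraph{Swap Coboundary Expansion.} Given any $h_\alpha$, the $k$ vertices of a random top face of $X$ are independent, and product distributions have constant swap expansion. Theorem~\ref{thm:hidden} glues the resulting local solutions. Its polynomial loss is absorbed by the exponential gain in Theorem~\ref{thm:spectral}.

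\begin{theorem}[Swap Coboundary Expansion]\label{thm:swap}
If $m\ge C\log k$, then $h^1(\F^rX,\Gamma)\ge 1/100$ for every group $\Gamma$ and every $r\ge0$ with $6(r+1)\le k$.
\end{theorem}

The weights on $X$ can be removed by attaching a label of bounded length to each vertex (Appendix~\ref{app}). This gives our main result.

\begin{theorem}[Elementary Bounded-Degree HDX]\label{thm:main}
For every $k\ge6$ and $\lambda\in(0,1)$ there is a strongly explicit infinite family of $k$-partite complexes $X'$, with the uniform measure on top faces, such that for every group $\Gamma$:
\begin{enumerate}[(i)]
\item \textbf{Local Spectral Expansion:} $X'$ is a $\lambda$-local spectral expander;
\item \textbf{Coboundary Expansion:} $h^1(X',\Gamma)\ge 1/100$;
\item \textbf{Swap Coboundary Expansion:} $h^1(\F^rX',\Gamma)\ge 1/100$ whenever $6(r+1)\le k$;
\item \textbf{Maximum Degree:} every vertex lies in at most $\exp\big((k\log(2/\lambda))^{O(1)}\big)$ top faces.
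\end{enumerate}
In particular, these complexes are simply connected.
\end{theorem}

Both the bound and the range in (iii) are optimal up to absolute constants. Indeed, $\wt(\delta f)\le3\,\dist(f,\delta g)$ always holds, and $\F^rX'$ has no triangles when $3(r+1)>k$. As in \cite{HR26}, coboundary expansion here refers to $1$-cochains. Hopkins and Ray also prove it for the proper links of their complexes. We neither use nor claim this for ours.

\subsection{Further Related Works}

\paragraph{Bounded-Degree Coboundary Expanders.} Subexponential swap bounds were proved for spherical buildings in \cite{DD24b}, and in bounded degree in \cite{DDL24,BLM24,OS25}. The strongest earlier bound we know of is due to Dikstein, Oppenheim and Valentiner-Branth \cite{DOV26}. They obtain $\Omega(r^{-34})$ for Kac--Moody--Steinberg complexes of dimension polynomial in $r$, over $\mathrm{Sym}_\ell$ with $\ell$ below the characteristic of the field. In a different direction, \cite{OAI26} constructs bounded-degree coboundary expanders over $\Fi_2$ for cochains of every dimension. That result is incomparable with ours.

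\paragraph{Simple High Dimensional Expanders.} The coset complexes of Kaufman and Oppenheim \cite{KO18} are elementary bounded-degree local spectral expanders. The abelian Cayley complexes of \cite{Gol23,DLW25,Mao26} have small but unbounded degree. Our starting point is the use of projected subspace flags in \cite{HR26}.

\paragraph{Sources of the Techniques.} Groups of polynomial moves with property (T) were studied by Caprace and Kassabov \cite{CK22}, and for general multilinear operations by Bartholdi and Kassabov \cite{BK23}. The idea that almost-symmetries of an approximate action of a Kazhdan group can be self-corrected, and then form an exact group, is due to Kun and Thom \cite{KT19}, building on \cite{Kun16}. Lemma~\ref{lem:correct} is a quantitative version for our setting. The commutator calculus follows the standard treatment of Steinberg groups, as in \cite{KM99}. Lemma~\ref{lem:product} is Gromov's random cone argument \cite{Gro10}, and Appendix~\ref{app} is in the spirit of \cite{FI20}.

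\section{Preliminaries}\label{sec:prelim}

All probability spaces are finite. Unless subscripted, implied constants are absolute. In particular they do not depend on $n,k,m$ or $\Gamma$.

\subsection{Partite Complexes and Spectral Expansion}

A (weighted) \emph{$k$-partite complex} is the joint distribution of random variables $V_1,\dots,V_k$ with disjoint ranges. Its faces are the subsets of tuples in the support. A random face of a given size is a uniformly random subset of that size of a random tuple. We write $V_I=(V_i)_{i\in I}$. The \emph{link} of a face is the conditional distribution of the remaining variables. The complex is a (one-sided) \emph{$\lambda$-local spectral expander} if, for each face with at most $k-2$ vertices, the random walk on the edges of its link has second eigenvalue at most $\lambda$.

Let $\cor(U,V)$ be the maximum of $\E[\phi(U)\phi'(V)]$ over mean-zero real functions of $L^2$-norm at most one. Let $\cor(U,V\mid W)$ be its largest value after conditioning on a value of $W$. For every function $\phi$ of $(U,W)$,
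\begin{equation}\label{eq:sample}
\big\|\E[\phi\mid V,W]-\E[\phi\mid W]\big\|_2\le\cor(U,V\mid W)\,\|\phi\|_2 .
\end{equation}

\begin{lemma}\label{lem:cor}
Consider a $k$-partite complex, and let $\lambda\ge0$.
\begin{enumerate}[(a)]
\item If $\cor(V_i,V_j\mid V_\sigma)\le\lambda$ for all $\sigma$ and all distinct $i,j\notin\sigma$, then it is a $\lambda$-local spectral expander.
\item If it is a $\lambda$-local spectral expander, then $\cor(V_I,V_{I'}\mid V_\sigma)\le k^2\lambda$ for all disjoint $I,I',\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) In a link with $\ell$ colors, the walk acts as $-1/(\ell-1)$ on mean-zero functions that are constant on each color. On functions with mean zero on each color, its Rayleigh quotient is at most $\lambda$.

(b) Testing the walk on functions supported on two colors gives the bound $k\lambda$ when $I,I'$ are singletons. By \eqref{eq:sample} and orthogonality, $\cor(U,(V,V'))^2\le\cor(U,V)^2+\cor(U,V'\mid V)^2$. Iterating on both sides gives $\sqrt{|I||I'|}\,k\lambda$.
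\end{proof}

\begin{theorem}[Trickle Down \cite{Opp18}]\label{thm:trickle}
Suppose that in an $L$-partite complex every link with at least two colors is connected, and every link with exactly two colors has second eigenvalue at most $\lambda\le 1/(2L)$. Then the complex is a $2\lambda$-local spectral expander.
\end{theorem}

\begin{fact}[\cite{Del76}]\label{fact:grassmann}
If $U\subset U'$ is a uniformly random flag of subspaces of dimensions $a<b$ in a finite vector space over $\Fi_2$, then $\cor(U,U')\le 2^{-(b-a)/2}$.
\end{fact}

\begin{lemma}[Majority]\label{lem:majority}
Let $\cor(U,U')\le\mu<1$, and let $\phi(U),\phi'(U')$ take values in any set. Then some value $\gamma$ has $\Pr[\phi\ne\gamma]\le\frac2{1-\mu}\Pr[\phi\ne\phi']$.
\end{lemma}
\begin{proof}
The indicators $I,I'$ of $\phi=\gamma$ and $\phi'=\gamma$ satisfy $\E(I-I')^2\ge(1-\mu)\Var I$. Sum over $\gamma$, and use $\sum_\gamma\Var I\ge1-\max_\gamma\Pr[\phi=\gamma]$.
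\end{proof}

\subsection{Coboundary Expansion and Faces Complexes}

A \emph{cochain} assigns an element $f(s,s')=f(s',s)^{-1}$ of $\Gamma$ to each oriented edge. Put $\delta f(s,s',s'')=f(s,s')f(s',s'')f(s'',s)$, and let $\wt(\delta f)$ be the probability that $\delta f\ne1$ on a random triangle. For $g$ defined on vertices, put $\delta g(s,s')=g(s)g(s')^{-1}$, and let $\dist(f,\delta g)$ be the probability that $f\ne\delta g$ on a random edge. We write $h^1(X,\Gamma)\ge\beta$ if every $f$ admits a $g$ with $\beta\,\dist(f,\delta g)\le\wt(\delta f)$.

The \emph{faces complex} $\F^rX$ has as vertices the faces of $X$ of size $r+1$. Its faces are the collections of pairwise disjoint such sets whose union is a face of $X$. A random edge or triangle is obtained by choosing a top face of $X$ and then uniformly random disjoint subsets of it. Thus $\F^0X=X$. The \emph{$r$-swap coboundary expansion} of $X$ over $\Gamma$ is $h^1(\F^rX,\Gamma)$.

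\subsection{Property (T)}

Subgroups $U,U'$ of a group are \emph{$\eps$-orthogonal} if the following holds in every unitary representation of $\langle U,U'\rangle$ without nonzero invariant vectors: a unit $U$-invariant vector and a unit $U'$-invariant vector have inner product at most $\eps$ in absolute value.

\begin{theorem}[Ershov and Jaikin-Zapirain \cite{EJ10}]\label{thm:EJ}
A group generated by three finite subgroups that are pairwise $\eps$-orthogonal, with $\eps<1/2$, has property (T).
\end{theorem}

\begin{theorem}[Ozawa \cite{Oza16}]\label{thm:ozawa}
Let $\Delta$ have property (T), let $\Sigma$ be a finite generating set, and put $\cL=\frac14\E_{u\in\Sigma}(2-u-u^{-1})$. Then $\cL^2-\kappa\cL=\sum_i b_i^*b_i$ for some $\kappa>0$ and finitely many $b_i\in\mathbb R[\Delta]$.
\end{theorem}

In particular, if $\Delta$ acts transitively on a finite set, every real function $\phi$ on that set obeys the \emph{Poincar\'e inequality} $\Var\,\phi\le\frac1{4\kappa}\E_{x,u}(\phi(ux)-\phi(x))^2$.

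\section{Spectral Expansion of the Closure Flags Complex}

\subsection{Links and Moves}

Fix a nonempty $\sigma\subseteq[L]$. A \emph{fiber} of $\sigma$ is the set of states with a given value of $v_\sigma$. The \emph{cuts} are the $c\in[3L]$ congruent modulo $L$ to an element of $\sigma$. Let $c^-$ be the cut before $c$, or $0$ if there is none. \emph{Segment $c$} consists of the registers in blocks $c^-+1,\dots,c$. The last cut exceeds $2L$, so the segments partition the registers. Put $D_c=Z_{c^-}+Z_{c-L}^+$. Here and below $Z_0=0$, and a summand $Z_l^+$ with $l\le0$ is omitted. Both $D_c$ and $Z_c$ are constant on a fiber.

\begin{lemma}\label{lem:fiber}
A fiber of $\sigma$ is the product, over the cuts $c$, of the set of tuples in $Z_c$ that are indexed by segment $c$ and span $Z_c$ modulo $D_c$. Given $v_\sigma$, colors lying in different arcs of the cycle $\mathbb Z/L$ with $\sigma$ removed are mutually independent.
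\end{lemma}
\begin{proof}
For $l'<l$ we have
\begin{equation}\label{eq:chain}
Z_l=Z_{l'}+Z_{l-L}^++\mathrm{span}(\text{blocks }l'+1,\dots,l).
\end{equation}
Taking $(l',l)=(c^-,c)$ gives the first claim by induction on $c$, since $D_c$ is determined by the spaces at earlier cuts. Next take $l'$ to be the last cut before $l$, or $0$. This shows that on a fiber, $v_i$ depends only on the segments $c$ whose interval $(c^-,c)$ contains a number congruent to $i$. Each such interval reduces into a single arc, which proves the second claim.
\end{proof}

A \emph{term} is a formal expression in the operations and in symbols $X_1,\dots,X_d$ for the registers. Symbols have depth $0$ and each operation adds one to the depth, so constants have depth $1$. For a set $\cT$ of terms, let $\cT^+$ consist of the terms obtained by applying one operation to members of $\cT$. Let $\cT_l$ consist of the symbols from blocks $1,\dots,l$, together with $\cT_{l-L}^+$ if $l>L$. By multilinearity, the values of $\cT_l$ span $Z_l$ and those of $\cT_l^+$ span $Z_l^+$.

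\begin{definition}[Moves]
A \emph{move} is an instruction $x_j\pe w$, where $w$ is a term of depth at most $2$ not containing $X_j$. It is an involution of $\Omega$ that \emph{writes on} $j$ and \emph{reads} the at most four registers in $w$. It is \emph{basic} if $w$ is one operation applied to distinct symbols. We identify $x_j\pe X_a$ with the basic move $x_j\pe 1X_a1$. A move is \emph{forward} if $w=X_a$ with $a<j$, or if $j$ lies in a block $l>L$ and $w\in\cT_{l-L}^+$.
\end{definition}

We record three observations.
\begin{enumerate}[(O1)]
\item A forward move changes no $Z_l$, by induction on $l$.
\item A transposition of two adjacent registers changes at most one $W_l$, and hence at most one $v_i$. If both registers lie in one segment of $\sigma$, it preserves $v_\sigma$.
\item Let $u$ be $x_j\pe w$, with $X_a$ occurring exactly once in $w$. Let $u'$ add to $x_a$ a function $w'$ of the registers other than $a,j$. Then $(uu')^2$ adds to $x_j$ the term $w$ with $w'$ substituted for $X_a$.
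\end{enumerate}
The constants generate $A$, since $\mS^i\mP\mR^j=E_{i+1,j+1}$. So by (O3), for $J\subseteq S\subseteq[d]$ with $|S\setminus J|\ge3$, the basic moves within $S$ that do not read $J$ generate all translations of $A^S$. In particular, they act transitively on $A^S$.

\begin{lemma}[Resampling]\label{lem:resample}
For nonempty $\sigma$ there is a random word of length $d^{O(1)}$, in forward moves and adjacent transpositions within segments, that sends every state to a uniformly random state of its fiber.
\end{lemma}
\begin{proof}
First apply a uniformly random invertible matrix over $\Fi_2$ to the registers of each segment. By Gaussian elimination this is a word of the required form. The space $D_c$ is spanned by the symbols of earlier segments together with $\cT_{c-L}^+$ (if $c>L$). These are $O(d^4)$ terms, and they read only earlier segments. For each $c$ in turn, add each such term to each register of segment $c$ independently with probability $1/2$. By Lemma~\ref{lem:fiber} the outcome is uniform on the fiber.

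It remains to conjugate each added move into a forward one by a permutation preserving the segments. A move adding an earlier symbol is already forward. For $w\in\cT_{c-L}^+$ with $c\le2L+1$, bring the written register into block $c$. Otherwise $c=2L+i$ with $i=\min\sigma$. Then blocks $1,\dots,i$ lie in one segment, and so do blocks $L+1,\dots,L+i$. Bring the registers that $w$ reads from these two ranges into blocks $1$ and $L+1$ respectively. Now $w\in\cT_{L+1}^+$.
\end{proof}

\subsection{Local Spectral Expansion Bound}

\begin{lemma}\label{lem:toplink}
If $\sigma=[L]\setminus\{i,i'\}$, then $\cor(v_i,v_{i'}\mid v_\sigma)\le 2^{-\Omega(m)}$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:fiber} we may assume $i'\equiv i+1$. Fix a fiber and mean-zero functions $\phi$ of $v_i$ and $\phi'$ of $v_{i'}$. Reveal the independent segments in order, and let $F,G$ be the martingale differences of $\phi,\phi'$ at segment $c$. By orthogonality and Cauchy--Schwarz it suffices to prove $|\langle F,G\rangle|\le2^{-\Omega(m)}\|F\|\|G\|$ for each $c$. One of $F,G$ vanishes unless $c^-=l-1$ and $c=l+2$ for some $l\equiv i$ with $l\le2L+1$.

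Translating the registers of segment $c$ by elements of $D_c$ preserves the fiber. Decompose $F=\sum F_\chi$ and $G=\sum G_\chi$ under this abelian group. Here $\chi=(\chi_a)$ assigns a linear functional on $D_c$ to each register $a$ of the segment.

\paragraph{Case 1: $l\le 2L$.} Fix the earlier segments. By \eqref{eq:chain}, $F$ depends only on the span of block $l$, and $G$ only on the span of blocks $l,l+1$. Thus $F_\chi=0$ unless $\chi$ is supported on block $l$. Also $\|G_\chi\|$ is constant on orbits of the group $\GL_{2m}$ acting on blocks $l,l+1$. Let $\chi\ne0$ be supported on block $l$, and choose $z$ with $(\chi_a(z))_a\ne0$. Along the orbit of $\chi$ this vector is uniform in $\Fi_2^{2m}\setminus\{0\}$. So at most a $2^{-m}$ fraction of the orbit is supported on block $l$, and
\[
|\langle F-F_0,G-G_0\rangle|\le2^{-m/2}\|F-F_0\|\,\|G-G_0\|.
\]
Modulo $D_c$, the segment is a fixed spanning tuple multiplied by a uniformly random invertible matrix. The mean-zero functions $F_0$ and $G_0$ depend only on the spans of the first $m$ and the first $2m$ rows of that matrix, respectively. Fact~\ref{fact:grassmann} gives $|\langle F_0,G_0\rangle|\le2^{-m/2}\|F_0\|\|G_0\|$.

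\paragraph{Case 2: $l=2L+1$.} Now $i=1$, the segment is the last block, and $D_c=Z_{2L}+Z_{L+3}^+$. Both functions are invariant under $\GL_m$ on the last block, which is transitive modulo $D_c$. Hence $F_0=G_0=0$.

Let $\chi\ne0$. By \eqref{eq:chain}, $G_\chi(x)=0$ unless every $\chi_a$ vanishes on $Z_{2L}+Z_{L+2}(x)^+$. So we may assume that some $\chi_a$ is nonzero on $Z_{L+3}^+$. The function $F_\chi$ is invariant under $\GL_{2m}\times\GL_{2m}$ acting on blocks $2,3$ and on blocks $L+2,L+3$. By Cauchy--Schwarz it is therefore enough to show that, for every $x$ in the fiber and a uniform $M$ in this group,
\begin{equation}\label{eq:hit}
\Pr_M\big[\chi_a\text{ vanishes on }Z_{L+2}(Mx)^+\big]\le(15/16)^{\lfloor m/4\rfloor}+2^{1-m}.
\end{equation}
Up to total variation distance $2^{1-m}$, the first $m$ rows of the two matrices in $M$ are independent and uniform. In that case the entries of $Mx$ in blocks $2$ and $L+2$ are independent, each uniform in the span of the corresponding pair of blocks of $x$.

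Choose $w\in\cT_{L+3}^+$ with $\chi_a(w(x))=1$. Replace each occurrence in $w$ of a symbol from blocks $2,3$ by a symbol from block $2$. Likewise replace each occurrence from blocks $L+2,L+3$ by a symbol from block $L+2$. Use distinct symbols for distinct occurrences. The new term $w'$ lies in $\cT_{L+2}^+$, and $\chi_a(w'(Mx))$ is a nonzero multilinear form in at most four independent uniform vectors. It equals $1$ with probability at least $1/16$. We can make $\lfloor m/4\rfloor$ such substitutions with disjoint sets of new symbols, which proves \eqref{eq:hit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
By Lemma~\ref{lem:resample}, (O1) and (O2), any two states of a fiber are joined within the fiber by steps that each change at most one vertex. The same holds for $\Omega$ itself: every basic move is conjugate to a forward one by a permutation of the registers, and basic moves act transitively. So all links with at least two colors are connected. Lemma~\ref{lem:toplink} and Theorem~\ref{thm:trickle} give the claim for $\CF$. Since $m\ge C\log k$, Lemma~\ref{lem:cor}(b) gives
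\begin{equation}\label{eq:allcor}
\cor(v_I,v_{I'}\mid v_\sigma)\le2^{-\Omega(m)}\qquad\text{for all disjoint }I,I',\sigma\subseteq[L].
\end{equation}
Lemma~\ref{lem:cor}(a) now gives the claim for $X$.
\end{proof}

\section{Coboundary Expansion}

This section proves Theorem~\ref{thm:hidden}. The first two subsections are exact algebra. The next two make that algebra robust, and the last applies it to $Y$.

\subsection{Rigidity of the Matrix Algebra}

A \emph{short identity} is an equation $w(z_1,\dots,z_r)=0$ valid in $A$, where $w$ is a sum of distinct terms of depth at most $2$, each containing every variable exactly once. There are $O(1)$ of them. The next lemma explains our choice of operations.

\begin{lemma}[Rigidity]\label{lem:rigid}
Let $B$ be an $\Fi_2$-vector space with multilinear operations, named as those of $A$, that satisfy all short identities. Let $\rho:B\to A$ be a linear map preserving the operations, and suppose $\mP z\mP=0$ whenever $\rho(z)=0$. Then $\rho$ is bijective.
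\end{lemma}
\begin{proof}
Short identities say that $B$ is an associative algebra with unit $1$, and that the unary operations $z\mapsto\mathsf Cz\mathsf C'$ agree with its product. They also include
\begin{gather*}
\mP^2=\mP,\qquad 1=\mP+\mS\mR,\qquad \mJ\mP\mJ=\mJ,\qquad T(\mJ)=\mK,\qquad \mK+\mS\mK=1,\\
T(\mS z\mR)=\mS T(z)\mR,\qquad T(z\mP)=z\mP,\qquad T(\mP z\mR)=0,\qquad \mS T(z)\mQ=0 .
\end{gather*}
Iterating these, we obtain for all $j\ge0$ and $z\in B$
\begin{align}
1&=\textstyle\sum_{i<j}\mS^i\mP\mR^i+\mS^j\mR^j,\label{eq:unit}\\
T(\mS^i\mP z\mR^j)&=0\qquad(0\le i<j),\label{eq:upper}\\
T(z\mP\mR^j)&=\mS^j\mR^jz\mP\mR^j.\label{eq:column}
\end{align}
To get \eqref{eq:column}, multiply $z$ on the left by \eqref{eq:unit} and discard the sum using \eqref{eq:upper}.

Let $I$ be the two-sided ideal generated by $\mP$, and let $e=\mS^n\mR^n$. By \eqref{eq:column},
\[
0=\mS\,T(\mR z\mP\mR^{n-1})\,\mQ=ez\mP\mR^{n-1}\mQ .
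\]
The element $\mR^{n-1}\mQ\mS^{n-1}+\mP$ lies in $\ker\rho$, so $\mP\mR^{n-1}\mQ\mS^{n-1}\mP=\mP$ by hypothesis. Multiplying the last display on the right by $\mS^{n-1}\mP$ gives $ez\mP=0$. Hence $eI=0$.

Since $\mJ\in I$, \eqref{eq:unit} gives $\mJ=\sum_{i<n}\mS^i\mP\mR^i\mJ$. Applying \eqref{eq:unit} on the right of $\mJ$, we then get
\[
\mJ=\sum_{j<n}\mJ\mS^j\mP\mR^j+\sum_{i<n}\mS^i\mP(\mR^i\mJ\mS^n)\mR^n .
\]
The map $T$ sends the first sum into $I$ by \eqref{eq:column}, and kills the second by \eqref{eq:upper}. So $\mK\in I$. Therefore $1\in I$, and $e=0$.

Now \eqref{eq:unit} gives $z=\sum_{i,j<n}\mS^i\,\mP(\mR^iz\mS^j)\mP\,\mR^j$ for every $z$. If $\rho(z)=0$, each summand vanishes, so $\rho$ is injective. It is surjective because the constants generate $A$.
\end{proof}

\subsection{Commutator Calculus}

Call a set of basic moves \emph{layered} if it involves at most $40$ registers, and these can be split into three ordered classes so that each move writes on the second or third class and reads only earlier classes. A \emph{layered relation} is a word in a layered set that acts trivially on states. Every element of the group generated by a layered set adds to each register a sum of terms of depth at most $2$. So this group has bounded order, and all layered relations follow from those of length at most an absolute constant $\ell_0$.

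Let $S$ be a set of at least $20$ registers. An \emph{operator} $E$ of arity $r\le2$ in a group is a family of elements $E_j^{\vec a}$, indexed by tuples $(j,a_1,\dots,a_r)$ of distinct registers of $S$. We say that $E_j^{\vec a}$ writes on $j$ and reads $\vec a$. Operators of arity $0$ are called \emph{vectors}. A \emph{system} is a set of operators, including a distinguished unary one written $e_{ja}$, such that:
\begin{enumerate}[(S1)]
\item all elements square to $1$, and two elements commute if neither reads the register that the other writes on;
\item $e_{ij}E_j^{\vec a}e_{ij}=E_j^{\vec a}E_i^{\vec a}$ for $i\notin\{j\}\cup\vec a$;
\item $e_{ab}E_j^{\vec a}e_{ab}=E_j^{\vec a}E_j^{\vec a'}$ for $a\in\vec a$ and $b\notin\{j\}\cup\vec a$, where $\vec a'$ is $\vec a$ with $a$ replaced by $b$.
\end{enumerate}
The basic moves form a system, with one operator for each operation and with $e_{ja}$ the move $x_j\pe X_a$. For them, every instance of (S1)--(S3) is a layered relation.

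\begin{lemma}\label{lem:calculus}
Let $y,y'$ be vectors in a system, and let $E$ be an operator of positive arity in it.
\begin{enumerate}[(a)]
\item Adjoining the vector $y+y'=(y_jy'_j)_j$ gives a system.
\item The element $(Ey)_j^{\vec b}=(E_j^{a,\vec b}y_a)^2$ is independent of $a$, and adjoining $Ey$ gives a system.
\item The vector $E(y)=Ey$ (for arity $1$) or $E(y,y')=(Ey)y'$ (for arity $2$) is additive in each argument.
\item Suppose the system contains an operator for each operation, with $e$ that of the identity map, and that these satisfy the layered relations. Then all short identities hold on vectors of the system.
\end{enumerate}
Each equation asserted here follows from $O(1)$ applications of the hypotheses.
\end{lemma}
\begin{proof}
Part (a) is immediate from (S1) and (S2).

(b) Suppress $j,\vec b$ and put $N_a=(E^ay_a)^2$. For a further register $a'$, the involutions $E^a$ and $y_{a'}$ commute. Conjugating by $e_{aa'}$ shows that $(E^aE^{a'}y_{a'}y_a)^2=1$. The pairs $\{E^a,y_a\}$ and $\{E^{a'},y_{a'}\}$ commute with each other, so this says $N_aN_{a'}=1$. Using a third register, we see that $N=N_a$ is independent of $a$ and that $N^2=1$.

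To check (S1) against an old element, choose $a$ outside its registers. It then holds between two elements of $Ey$ as well, by expanding one of them with a fresh auxiliary register. Next, $y_aE_jy_a=E_jN_j$. So for $a\ne i$, conjugation by $e_{ij}$ sends $N_j$ to
\[
(E_jE_iy_a)^2=E_jE_i\cdot E_jN_j\cdot E_iN_i=N_jN_i,
\]
where the last step uses (S1). This is (S2). The same computation, with $E^{a,b}E^{a,b'}$ in place of $E_jE_i$, gives (S3).

(c) Conjugation by $y_ay_a'$ sends $E^a$ to $E^a\,(Ey)\,(Ey')$, so $E(y+y')=(Ey)(Ey')$ componentwise. If $E$ is binary, conjugating this product by a component of a third vector in the same way gives additivity in the first argument.

(d) Let $w(z_1,\dots,z_r)=0$ be a short identity, and let $y^1,\dots,y^r$ be vectors. Fix $j$ and further registers $o_1,\dots,o_r$. The restriction of the system to $S'=S\setminus\{o_1,\dots,o_r\}$ remains a system when we adjoin the vectors $\xi^l=(e_{io_l})_{i\in S'}$. By (S3), an operator applied to distinct $\xi^l$'s is that operator reading the corresponding $o_l$'s. Hence $w(\xi^1,\dots,\xi^r)_j$ is a word in a layered set, whose classes are the $o_l$'s, two auxiliary registers, and $j$. By (O3) this word acts on states by adding $w(x_{o_1},\dots,x_{o_r})=0$ to $x_j$. It is thus a layered relation, and equals $1$.

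Conjugation by $y^l_{o_l}$ replaces $\xi^l$ by $\xi^l+y^l$, and fixes the rest of the system on $S'$. So $w(\xi^1+\epsilon_1y^1,\dots,\xi^r+\epsilon_ry^r)_j=1$ for all $\epsilon\in\{0,1\}^r$. Multiplying over $\epsilon$ and using (c) gives $w(y^1,\dots,y^r)_j=1$.
\end{proof}

\subsection{Self-Correction}

For a set $S$ of registers, let $\cG$ be the group of permutations of $A^S\times\Gamma$ of the form $(x,\gamma)\mapsto(ux,\vartheta(x)\gamma)$. Here $u$ is a permutation of $A^S$ and $\vartheta:A^S\to\Gamma$, and we call the element a \emph{lift} of $u$. The distance $\dist$ between two elements of $\cG$ is the fraction of $x$ over which they differ. This metric is bi-invariant. Hence \emph{an equation derived by $\ell$ applications of relations that hold up to distance $\eta$ holds up to distance $\ell\eta$.} We use this throughout.

\begin{definition}[Models]
An \emph{$\eta$-model} on $A^S$ is a choice of a lift $\hat u$ for every basic move $u$ within $S$, such that:
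\begin{enumerate}[(M1)]
\item every layered relation of length at most $\ell_0$ holds up to distance $\eta$;
\item the lift of $x_j\pe\mP X_a\mP$ is within $\eta$ of the element that acts as the lift of $x_j\pe\mP$ over states with $(x_a)_{11}=1$, and as the identity over all other states.
\end{enumerate}
\end{definition}

An $\eta$-model is an $\eta'$-model for all $\eta'>\eta$, and distances take finitely many values. So we may always assume $\eta>0$.

In this subsection $32\le|S|\le40$. For $J\subseteq S$ with $|J|\le2$, let $\Sigma_J$ be the set of basic moves within $S$ that do not read $J$. Let $\Delta_J$ be the abstract group with generators $\Sigma_J$, subject to the layered relations among them. It acts transitively on $A^S$. Only finitely many presentations arise as $n$ varies, so all constants attached to these groups are absolute.

\begin{lemma}\label{lem:T}
The group $\Delta_J$ has property (T).
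\end{lemma}
\begin{proof}
Split $S\setminus J$ into sets $S_1,S_2,S_3$ of size at least $10$, with indices taken modulo $3$. Let $U_i$ be the finite abelian group generated by the basic moves that read only $S_{i+1}$ and write on $S_i\cup J$. By (S2) and (S3), these groups generate every $e_{ab}$ with $b\notin J$, and then all of $\Delta_J$. By Theorem~\ref{thm:EJ} and symmetry, it suffices to show that $U_1,U_2$ are $\eps$-orthogonal with $\eps^2=(3/4)^5<1/4$.

The generators of $U_1$ and $U_2$ form a layered set, so we may compute with their action on states. The $U_2$-conjugates of $U_1$ generate an abelian normal subgroup $N$ of $\langle U_1,U_2\rangle$. We claim that every nonzero homomorphism $\chi:N\to\Fi_2$ satisfies
\begin{equation}\label{eq:angle}
\Pr_{u\in U_2}\big[\chi(uU_1u^{-1})=0\big]\le(3/4)^5 .
\end{equation}
A random $u$ adds to the registers $a\in S_2$ independent uniform elements $w_a$ of a fixed space $\mathcal W$ of functions of $x_{S_3}$. The map $\chi$ is nonzero on some conjugate of some generator of $U_1$. Suppose first that this generator is $x_j\pe X_aX_b$. Write $\omega(y,y')$ for the value of $\chi$ on the element of $N$ that adds $yy'$ to $x_j$. There are three cases.
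\begin{itemize}
\item Suppose $\omega\neq0$ on $\mathcal W\times\mathcal W$. Take five disjoint pairs $(a',b')$ in $S_2$. The bits $\omega(x_{a'}+w_{a'},x_{b'}+w_{b'})$ are independent. Each is a nonzero bi-affine function of $(w_{a'},w_{b'})$, and so equals $1$ with probability at least $1/4$.
\item Otherwise, suppose $\omega(x_a,\cdot)\ne0$ on $\mathcal W$. Given $w_a$, the values $\omega(x_a+w_a,x_{b'}+w_{b'})$ for $b'\ne a$ are at least nine independent fair bits. The case $\omega(\cdot,x_b)\ne0$ is symmetric.
\item In the remaining case, $\omega(x_a+w_a,x_b+w_b)$ is identically $1$.
\end{itemize}
For a unary generator, the same reasoning gives either ten independent fair bits or a bit that is identically $1$. A generator of arity $0$ commutes with $U_2$. This proves \eqref{eq:angle}.

Now take a unitary representation of $\langle U_1,U_2\rangle$ without invariant vectors, and unit vectors $F,G$ fixed by $U_1,U_2$ respectively. Decompose them under $N$. Then $G_0$ is invariant, so it is zero. Also $F_\chi=0$ unless $\chi(U_1)=0$, and $\|G_\chi\|$ is constant on $U_2$-orbits. So \eqref{eq:angle} gives $|\langle F,G\rangle|^2\le(3/4)^5$.
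\end{proof}

\begin{lemma}[Self-Correction]\label{lem:correct}
There are absolute constants $C_1\ge1$ and $\nu_0>0$ such that the following hold in every $\eta$-model on $A^S$.
\begin{enumerate}[(a)]
\item Suppose $t\in\cG$ commutes up to $\nu$ with $\hat u$ for all $u\in\Sigma_J$, and $\dist(t,1)\le1/2$. Then $\dist(t,1)=O(\nu)$.
\item Suppose $t$ lifts a translation $\bar t$ of register $j$, and commutes up to $\nu\le\nu_0$ with $\hat u$ for all $u\in\Sigma_{\{j\}}$. Then some lift $t'$ of $\bar t$ with $\dist(t,t')=O(\nu)$ commutes with all these $\hat u$ up to $C_1\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Each $u\in\Sigma_J$ preserves, up to measure $\nu$, the set of states over which $t$ is the identity. Apply the Poincar\'e inequality to its indicator.

(b) Write $\hat u(x,\gamma)=(ux,\vartheta_u(x)\gamma)$ and $t(x,\gamma)=(\bar tx,\vartheta(x)\gamma)$. Since $\bar t$ commutes with each $u\in\Sigma_{\{j\}}$, conjugation by $\hat u$ acts on the graph of $\vartheta$ through the permutation
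\[
\tilde u(x,\gamma)=\big(ux,\ \vartheta_u(\bar tx)\,\gamma\,\vartheta_u(x)^{-1}\big).
\]
These permutations define a unitary representation of the free group on $\Sigma_{\{j\}}$ on $L^2(A^S,\ell^2\Gamma)$. Each defining relator of $\Delta_{\{j\}}$ acts trivially over all but a $2\eta$ fraction of states. Put $\mathcal E(\zeta)=\langle\cL\zeta,\zeta\rangle=\frac14\E_u\|\tilde u\zeta-\zeta\|^2$, and note that $0\le\cL\le1$. The identity in Theorem~\ref{thm:ozawa} uses boundedly many relators. So whenever every $\zeta_x$ is a probability vector on $\Gamma$,
\[
\|\cL\zeta\|^2\ge\kappa\,\mathcal E(\zeta)-C_2\eta
\]
for an absolute constant $C_2>0$.

Let $\zeta^0$ be the indicator of the graph of $\vartheta$, and put $\zeta^{l+1}=(1-\cL)\zeta^l$. These consist of probability vectors. We have $\mathcal E(\zeta^0)\le\nu$ and
\[
\mathcal E(\zeta^{l+1})\le\mathcal E(\zeta^l)-\|\cL\zeta^l\|^2,\qquad \|\zeta^{l+1}-\zeta^l\|^2\le\mathcal E(\zeta^l).
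\]
Stop at the first iterate $\zeta$ with $\mathcal E(\zeta)\le2C_2\eta/\kappa$. Until then the energy shrinks by a factor $1-\kappa/2$ per step, so $\|\zeta-\zeta^0\|^2=O(\nu)$.

The function $\phi(x)=\|\zeta_x\|_\infty$ has mean at least $0.9$ if $\nu_0$ is small. It satisfies $\E_{x,u}(\phi(ux)-\phi(x))^2\le4\mathcal E(\zeta)$. By the Poincar\'e and Chebyshev inequalities, $\phi\ge3/4$ outside a set of measure $O(\eta)$. Define $t'$ by letting $\vartheta'(x)$ maximize $\zeta_x$.

If $\vartheta'(x)\ne\vartheta(x)$ then $\|\zeta_x-\zeta^0_x\|\ge1/2$, so $\dist(t,t')=O(\nu)$. If $\phi(x),\phi(ux)\ge3/4$ and $\tilde u(x,\vartheta'(x))\ne(ux,\vartheta'(ux))$, then $\|(\tilde u\zeta-\zeta)_{ux}\|\ge1/2$. So $t'$ commutes with $\hat u$ up to $O(\eta)$, with a constant that does not depend on $\nu$.
\end{proof}

\subsection{Every Model is Nearly Trivial}

Given a model, an \emph{$\eps$-vector} with \emph{value} $z\in A$ is a tuple $t=(t_j)_{j\in S}$ with two properties. First, $t_j$ lifts the translation $x_j\pe z$. Second, all instances of (S1) and (S2) that involve $t$, alone or with the operators of the model, hold up to $\eps$.

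\begin{proposition}\label{prop:vectors}
Consider an $\eta$-model on $A^S$, where $32\le|S|\le40$.
\begin{enumerate}[(a)]
\item There are $O(\eta)$-vectors $\tau(z)$ of value $z$, for $z\in A$, such that all the equations $\tau_i(z)\tau_j(z')=\tau_j(z')\tau_i(z)$ and $\tau_j(z)\tau_j(z')=\tau_j(z+z')$ hold up to $O(\eta)$.
\item Every $\eta$-vector $t$ of value $0$ has $\dist(t_j,1)=O(\eta)$ for all $j$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume that $\eta$ is below a small absolute constant. Let $t$ be a tuple in which $t_j$ lifts $x_j\pe\rho(t)$, for some $\rho(t)\in A$. Call $t$ \emph{good} if each $t_j$ commutes up to $C_1\eta$ with the lifts of $\Sigma_{\{j\}}$, and each of the elements
\[
t_j^2,\qquad [t_i,t_j],\qquad \hat e_{ij}t_j\hat e_{ij}(t_jt_i)^{-1}
\]
is within $1/2$ of the identity. Call good tuples $t,t'$ \emph{compatible} if every $[t_i,t'_j]$ is within $1/2$ of the identity, and \emph{equivalent} if every $t_j^{-1}t_j'$ is.

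Each of these test elements commutes up to $O(\eta)$ with the lifts of $\Sigma_{\{i,j\}}$. The only case that needs comment is $\hat e_{ij}t_j\hat e_{ij}$ against a lift $E_j^{\vec a}$ writing on $j$. Up to $O(\eta)$, conjugation by $E_j^{\vec a}$ multiplies both copies of $\hat e_{ij}$ by $E_i^{\vec a}$. That element commutes with $\hat e_{ij}$ and $t_j$, so its two copies cancel. By Lemma~\ref{lem:correct}(a), \emph{every bound $1/2$ above therefore improves automatically to $O(\eta)$}. In particular, good tuples are $O(\eta)$-vectors and equivalence is transitive.

The seven constant operators of the model are good and pairwise compatible. An $\eta$-vector is good and compatible with them. By Zorn's lemma, choose a maximal family $\mathcal V$ of pairwise compatible good tuples that contains the constants and, for (b), the given vector. Let $B$ be its set of equivalence classes.

Take $t,t'\in\mathcal V$. Let $y$ be $t+t'$ or the result of an operation on $t,t'$, formed as in Lemma~\ref{lem:calculus} with any auxiliary registers. By (O3), $\rho(y)$ is the corresponding expression in $\rho(t),\rho(t')$. For each $t''\in\mathcal V$, the model together with $t,t',t''$ satisfies (S1)--(S3) up to $O(\eta)$. By Lemma~\ref{lem:calculus}, $y$ is an $O(\eta)$-vector that commutes with $t''$ up to $O(\eta)$. Correct each $y_j$ using Lemma~\ref{lem:correct}(b). This moves it by $O(\eta)$ and restores the bound $C_1\eta$. Since $\eta$ is small, the corrected tuple is good and compatible with all of $\mathcal V$. By maximality it lies in $\mathcal V$.

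Changing representatives or auxiliary choices moves the result by $O(\eta)$. So addition and the operations are well defined on $B$. Every equation of Lemma~\ref{lem:calculus} holds up to $O(\eta)\le1/2$ on representatives, and hence exactly in $B$. Thus $B$ is an $\Fi_2$-vector space with multilinear operations satisfying the short identities. Equivalent tuples have the same value, so $\rho$ descends to a homomorphism $B\to A$.

Suppose $\rho(t)=0$. Then $t_a$ lifts the identity, and commutes up to $O(\eta)$ with the lift of $x_j\pe\mP$. By (M2), it also commutes up to $O(\eta)$ with the lift of $x_j\pe\mP X_a\mP$. This says that $\mP t\mP=0$ in $B$. By Lemma~\ref{lem:rigid}, $\rho$ is bijective. Injectivity gives (b), and representatives of $\rho^{-1}(z)$ give (a).
\end{proof}

For $\theta:A^S\to\Gamma$ and a permutation $u$ of $A^S$, define the lift
\[
u^\theta(x,\gamma)=(ux,\ \theta(ux)\theta(x)^{-1}\gamma).
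\]
The map $u\mapsto u^\theta$ is a homomorphism. Moreover,
\begin{equation}\label{eq:gauge}
u^\theta\text{ and }u^{\theta'}\text{ agree over }x\iff \theta(x)^{-1}\theta'(x)=\theta(ux)^{-1}\theta'(ux).
\end{equation}
We identify $y\in A^S$ with the translation by $y$.

\begin{lemma}\label{lem:regular}
Let $S$ be any set of registers. Suppose lifts $\tau(y)$ of the translations satisfy $\dist(\tau(y)\tau(y'),\tau(y+y'))\le\eps$ for all $y,y'$. Then some $\theta$ has $\dist(\tau(y),y^\theta)\le3\eps$ for all $y$.
\end{lemma}
\begin{proof}
Choose a state $x_0$ over which the equation fails for at most an $\eps$ fraction of the pairs $(y,y')$. Define $\theta$ by $\tau(y')(x_0,1)=(x_0+y',\theta(x_0+y'))$. Then $\E_y\,\dist(\tau(y),y^\theta)\le\eps$. For a fixed $y$, compare $\tau(y)$ with $\tau(y+y')\tau(y')$ and average over $y'$.
\end{proof}

\begin{proposition}\label{prop:trivial}
For every $\eta$-model on $\Omega=A^d$ there is a $\theta$ such that $\dist(\hat u,u^\theta)=O(d^2\eta)$ for all basic moves $u$.
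\end{proposition}
\begin{proof}
\emph{Step 1: boundedly many registers.} We first prove the bound $O(\eta)$ for a model on $A^S$ with $34\le|S|\le40$. Take the vectors of Proposition~\ref{prop:vectors}(a), and apply Lemma~\ref{lem:regular} to the lifts $\prod_j\tau_j(y_j)$. This yields $\theta$. We may replace each $\tau_j(z)$ by the $\theta$-lift of the same translation, which is $O(\eta)$-close to it. The $\tau(z)$ remain $O(\eta)$-vectors, and now they add and commute exactly.

Let $u$ be the move $x_j\pe F(X_{\vec a})$, and write $\hat F_j^{\vec a}$ for its lift. Put $S'=S\setminus\vec a$, so $|S'|\ge32$. For $\xi\in A^{\vec a}$ consider the slice $\{x_{\vec a}=\xi\}\cong A^{S'}$. On this slice the elements
\[
t_i=\hat F_i^{\vec a}\,\tau_i(F(\xi)),\qquad i\in S',
\]
lift the identity. Let $\eta_\xi$ be the least number such that the moves within $S'$ give an $\eta_\xi$-model on the slice and $t$ is an $\eta_\xi$-vector.

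We claim $\E_\xi\,\eta_\xi=O(\eta)$. Write $\tau_i(F(\xi))=\tau_i(z)\tau_i(z+F(\xi))$ with $z$ uniform. The two factors commute exactly. So $\eta_\xi$ is bounded by the errors on the slice of $O(1)$ relations, each involving the model and at most one of $\tau(z)$ and $\tau(z+F(\xi))$. For every fixed argument of $\tau$, such a relation holds up to $O(\eta)$ on $A^S$. Each of $z$ and $z+F(\xi)$ is independent of $\xi$, which proves the claim.

By Proposition~\ref{prop:vectors}(b), $\hat u$ is within $O(\eta_\xi)$ of $\tau_j(F(\xi))=u^\theta$ on the slice. Averaging over $\xi$ completes this step.

\emph{Step 2: gluing.} For each $S\subseteq[d]$ with $34\le|S|\le40$, apply Step 1 on every \emph{$S$-slice}, obtained by fixing the registers outside $S$. A model on $S$ is subject to $O(1)$ conditions, so the errors average to $O(\eta)$. We obtain $\theta_S:\Omega\to\Gamma$ with $\dist(\hat u,u^{\theta_S})=O(\eta)$ for all basic $u$ within $S$.

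Let $S\subseteq S'$ be two such sets. By \eqref{eq:gauge}, each basic move within $S$ changes $\theta_S^{-1}\theta_{S'}$ with probability $O(\eta)$. Apply the Poincar\'e inequality to the indicators of its values and sum. It follows that this function is constant on each $S$-slice, outside a set of total measure $O(\eta)$. Hence $\dist(u^{\theta_S},u^{\theta_{S'}})=O(\eta)$ for \emph{every} permutation $u$ preserving the $S$-slices.

Let $S_0=[34]$, and let $\tau_i(z)$ be the $\theta_{S_0\cup\{i\}}$-lift of $x_i\pe z$. Comparing with $\theta_{S_0\cup\{i,j\}}$ shows that $\tau_i(z)$ and $\tau_j(z')$ commute up to $O(\eta)$. So Lemma~\ref{lem:regular} applies to $\prod_i\tau_i(y_i)$ with $\eps=O(d^2\eta)$, and yields $\theta$.

Given a basic move $u$, let $S$ consist of $S_0$ and the registers of $u$. Every translation $y$ supported on $S$ has $\dist(y^\theta,y^{\theta_S})=O(d^2\eta)$. By \eqref{eq:gauge}, $\theta^{-1}\theta_S$ is constant on $S$-slices outside measure $O(d^2\eta)$. Thus $u^\theta$ is within $O(d^2\eta)$ of $u^{\theta_S}$, and hence of $\hat u$.
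\end{proof}

\subsection{From Cochains to Models}

\begin{proof}[Proof of Theorem~\ref{thm:hidden}]
Let $f$ be a cochain on $Y$ and let $\eta=\wt(\delta f)$. In this proof, $\approx$ means distance at most $d^{O(1)}\eta$.

\paragraph{Three exact actions.} Put $f_1=1$, and $f_\alpha(x)=f(h_\alpha(x),h_1(x))$ for $\alpha=2,3$. Outside an $\eta$ fraction of states,
\begin{equation}\label{eq:edge}
f(h_\alpha(x),h_\beta(x))=f_\alpha(x)f_\beta(x)^{-1}\qquad\text{for all }\alpha\ne\beta .
\end{equation}
Let $K_\alpha$ be the group of permutations of $\Omega$ that preserve $h_\alpha$. For $u\in K_\alpha$ put $\psi_\alpha(u)=u^{f_\alpha^{-1}}$, the inverse being pointwise. Each $\psi_\alpha$ is a homomorphism. By \eqref{eq:gauge} and \eqref{eq:edge}, $\dist(\psi_\alpha(u),\psi_\beta(u))\le2\eta$ for $u\in K_\alpha\cap K_\beta$.

By (O1) and (O2), forward moves lie in all three groups, and adjacent transpositions lie in at least two. For such a $u$, write $\psi(u)$ for $\psi_\alpha(u)$ with the least admissible $\alpha$.

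\paragraph{Lifting permutations.} Any two adjacent transpositions lie in a common $K_\alpha$. So the Coxeter relations of $\mathrm{Sym}_d$ hold for $\psi$ up to $O(\eta)$. A word of length $d^{O(1)}$ can be brought to the insertion-sort normal form, one letter at a time, using $d^{O(1)}$ Coxeter relations. For a permutation $\pi$ of the registers, let $\hat\pi$ be the product of the $\psi$-lifts along its normal form. Then the product along any word of length $d^{O(1)}$ for $\pi$ is $\approx\hat\pi$. In particular $\hat\pi\hat\pi'\approx\widehat{\pi\pi'}$.

\paragraph{Lifting moves.} We claim that if a move $u$ and its relabeling $\pi u\pi^{-1}$ are both forward, then
\begin{equation}\label{eq:slide}
\hat\pi\,\psi(u)\,\hat\pi^{-1}\approx\psi(\pi u\pi^{-1}).
\end{equation}
If $\pi$ is an adjacent transposition, everything lies in one $K_\alpha$ and the error is $O(\eta)$. In general, call a move \emph{standard} if it writes on register $d$ and the registers it reads are $1,\dots,r$ for some $r$. Standard moves are forward. A forward move can be made standard by sliding the registers it reads to the left, in order, and the written register to the right. It stays forward throughout. Two standard relabelings of a move differ by a permutation that preserves $[r]$ and fixes $d$. Thus $\pi$ is a product of $O(d^2)$ adjacent transpositions along which the move stays forward, and \eqref{eq:slide} follows.

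For a basic move $u$, put $\hat u=\hat\pi^{-1}\psi(\pi u\pi^{-1})\hat\pi$, where $\pi$ is any permutation that makes $u$ forward. By \eqref{eq:slide}, the choice of $\pi$ is immaterial up to $\approx$. Since $m\ge40$, a single $\pi$ can send the three classes of a layered set into blocks $1$, $L+1$ and $2L+1$, which makes all its moves forward. On forward moves, $\psi(u)$ is just $(x,\gamma)\mapsto(ux,\gamma)$. These lifts satisfy (M1) exactly. They also satisfy (M2) exactly, because $\mP z\mP=z_{11}\mP$. Conjugating back by $\hat\pi$, we see that the $\hat u$ form a $d^{O(1)}\eta$-model. Proposition~\ref{prop:trivial} gives $\theta$ with $\hat u\approx u^\theta$ for all basic $u$.

\paragraph{Decoding.} We next show that $\psi(u)\approx u^\theta$ for every adjacent transposition and every forward move $u$. For forward basic moves this holds because $\psi(u)\approx\hat u$.

Let $\pi=(a,a+1)\in K_\alpha$. The move $e=e_{a+1,a}$ is forward. The move $e'=\pi e\pi$ lies in $K_\alpha$ and has $\psi_\alpha(e')\approx\hat e'$. Since $\pi=ee'e$, we get $\psi(\pi)\approx\pi^\theta$.

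Every standard move is a bounded word in forward basic moves. Indeed, by (O3), $x_d\pe F(w_1,w_2)$ is an iterated commutator of $x_d\pe F(X_{b_1},X_{b_2})$ with the moves $x_{b_l}\pe w_l$, where $b_1,b_2$ lie in block $L+1$. Smaller arities are the same. The move $x_b\pe w_l$ is basic unless $w_l=X_aX_a$, in which case it is the commutator of $x_b\pe X_aX_5$ and $x_5\pe X_a$. So the claim holds for standard moves, and by \eqref{eq:slide} for all forward moves.

Now let $u$ be the random word of Lemma~\ref{lem:resample} for the colors congruent to $\alpha$ modulo $4$. Its letters lie in $K_\alpha$, so $\psi_\alpha(u)\approx u^\theta$. By \eqref{eq:gauge}, the function $g_\alpha=f_\alpha\theta$ agrees at two random states of a fiber of $h_\alpha$, except with probability $d^{O(1)}\eta$. Let $g(h)$ be its most common value on the fiber of $h$. Then $g(h_\alpha(x))=g_\alpha(x)$ except with probability $d^{O(1)}\eta$. Since $g_\alpha g_\beta^{-1}=f_\alpha f_\beta^{-1}$, \eqref{eq:edge} gives $\dist(f,\delta g)\le d^{O(1)}\eta$.
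\end{proof}

\section{The Faces Complexes}

\subsection{Product Distributions}

\begin{lemma}\label{lem:product}
Let $P$ be a $k$-partite complex whose variables are independent, and let $6(r+1)\le k$.
\begin{enumerate}[(a)]
\item $h^1(\F^rP,\Gamma)\ge1/5$ for every group $\Gamma$.
\item Every function $\phi$ on the vertices of $\F^rP$ has a value $\gamma$ with $\Pr_s[\phi(s)\ne\gamma]\le2\Pr_{ss'}[\phi(s)\ne\phi(s')]$, where $ss'$ is a random edge.
\end{enumerate}
\end{lemma}
\begin{proof}
To choose a \emph{fresh} vertex avoiding some given vertices, pick $r+1$ random colors not used by them and sample new independent values for those colors.

(a) Let $f$ be a cochain. Pick a random vertex $s_0$. For each vertex $s$ pick a fresh $\bar s$ avoiding $s$ and $s_0$, and put $g(s)=f(s,\bar s)f(\bar s,s_0)$. For a random edge $ss'$, pick a fresh $w$ avoiding the pentagon $s_0,\bar s,s,s',\bar s'$. By independence and the symmetry among the colors, each side of the pentagon forms a correctly distributed random triangle with $w$. If $\delta f=1$ on all five triangles, then $f(s,s')=\delta g(s,s')$. So $\E\,\dist(f,\delta g)\le5\,\wt(\delta f)$.

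(b) Take two independent vertices and a fresh vertex avoiding both. The fresh vertex forms a random edge with each of them. Apply a union bound, and fix the best choice of one of the two.
\end{proof}

\subsection{Coboundary Expansion}

The gluing step uses nothing about subspaces, so we state it in general.

\begin{proposition}\label{prop:transfer}
There is an absolute constant $C_3$ with the following property. Let $V=(V_1,\dots,V_k)$ and $H=(H_1,H_2,H_3)$ be jointly distributed, and let $X$ and $Y$ be the complexes they define. Suppose that for some $0<\mu\le1/22$:
\begin{enumerate}[(a)]
\item given any one or any two of the $H_\alpha$, the $V_i$ are independent;
\item any two disjoint sets of these $k+3$ variables have $\cor\le\mu$, given any set of the remaining ones;
\item $h^1(Y,\Gamma)\ge C_3\mu^2$.
\end{enumerate}
Then $h^1(\F^rX,\Gamma)\ge1/100$ whenever $6(r+1)\le k$.
\end{proposition}
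\begin{proof}
Let $f$ be a cochain on $\F^rX$ and let $\eps=\wt(\delta f)$. We may assume $\eps\le1/100$. Sample a triangle $ss's''$ inside $V$, choosing its colors independently of $(V,H)$. The letter $R$ will denote various random variables with $\|R\|_2=O(\mu\sqrt\eps)$. We repeatedly apply \eqref{eq:sample} to $[0,1]$-valued functions of mean $O(\eps)$, which have norm $O(\sqrt\eps)$.

\paragraph{Local solutions.} By \eqref{eq:sample}, $\Pr[\delta f\ne1\mid H_\alpha]\le\eps+R$. For each value $h$ of $H_\alpha$, (a) and Lemma~\ref{lem:product}(a) give a function $g_h$ such that the event $\mathcal E_\alpha=\{f(s,s')\ne\delta g_{H_\alpha}(s,s')\}$ satisfies
\[
\Pr[\mathcal E_\alpha\mid H_\alpha]\le5\Pr[\delta f\ne1\mid H_\alpha].
\]
So $\Pr[\mathcal E_\alpha]\le5\eps$. Since $\Pr[\mathcal E_\alpha\mid V,H]$ is a function of $(V,H_\alpha)$, \eqref{eq:sample} gives $\Pr[\mathcal E_\alpha\mid H_\alpha,H_\beta]\le5\eps+R$.

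\paragraph{A cochain on $Y$.} Outside $\mathcal E_\alpha\cup\mathcal E_\beta$, the function $g_{H_\alpha}^{-1}g_{H_\beta}$ agrees at $s$ and $s'$. By (a) and Lemma~\ref{lem:product}(b), there is a cochain $c$ on $Y$ such that the event $\mathcal D_{\alpha\beta}=\{g_{H_\alpha}(s)^{-1}g_{H_\beta}(s)\ne c(H_\alpha,H_\beta)\}$ satisfies
\[
\Pr[\mathcal D_{\alpha\beta}\mid H_\alpha,H_\beta]\le2\Pr[\mathcal E_\alpha\cup\mathcal E_\beta\mid H_\alpha,H_\beta].
\]
So $\Pr[\mathcal D_{\alpha\beta}]\le20\eps$. A third use of \eqref{eq:sample} gives $\Pr[\mathcal D_{\alpha\beta}\mid H]\le20\eps+R$.

If some $s$ avoids all of $\mathcal D_{12},\mathcal D_{23},\mathcal D_{31}$, then $\delta c(H)=1$. Thus $\delta c(H)\ne1$ forces $60\eps+R\ge1$, and hence $R\ge0.4$. By Markov's inequality applied to $R^2$,
\[
\wt(\delta c)=O(\mu^2\eps).
\]

\paragraph{Gluing.} By (c), for large $C_3$ there is a function $\gamma$ on the vertices of $Y$ with
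\[
\Pr[c(H_1,H_2)\ne\gamma(H_1)\gamma(H_2)^{-1}]\le\eps .
\]
Replace each $g_h$ by $g_h\,\gamma(h)$, which does not change $\delta g_h$. Now $\Pr[g_{H_1}(s)\ne g_{H_2}(s)]\le21\eps$. Conditioned on $s$, (b) gives $\cor(H_1,H_2)\le\mu$. So Lemma~\ref{lem:majority} yields values $g(s)$ with
\[
\Pr[g_{H_1}(s)\ne g(s)]\le\tfrac{2}{1-\mu}\cdot21\eps\le44\eps .
\]
Therefore $\dist(f,\delta g)\le\Pr[\mathcal E_1]+2\cdot44\eps\le93\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:swap}]
Apply Proposition~\ref{prop:transfer} with $V_i=v_{4i}(x)$ and $H_\alpha=h_\alpha(x)$. The colors in any one $h_\alpha$ separate the multiples of $4$ around the cycle $\mathbb Z/L$, so Lemma~\ref{lem:fiber} gives (a). Equation \eqref{eq:allcor} gives (b) with $\mu=2^{-\Omega(m)}$. Theorem~\ref{thm:hidden} gives $h^1(Y,\Gamma)\ge(km)^{-O(1)}$, which implies (c) when $m\ge C\log k$.
\end{proof}

\appendix
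\section{Removing the Weights}\label{app}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $m=\lceil C\log(k/\lambda)\rceil$, so that Theorem~\ref{thm:swap} applies and the bound in \eqref{eq:allcor} is at most $\lambda$. The weight of a top face $s$ of $X$ is proportional to the number $w(s)$ of states giving it, and $w(s)\le D=2^{O(d^5)}$.

Let $M=\lceil C\lambda^{-2}\log(D/\lambda)\rceil$, and let $Q$ be the smallest $\Fi_2$-vector space with $|Q|\ge DM$. For each $w\le D$ fix a set $R_w\subseteq Q$ of size $wM$ on which every nontrivial character has mean at most $\lambda$ in absolute value. A random subset works, by Hoeffding's inequality and a union bound. These sets do not depend on $n$.

The vertices of $X'$ are the vertices of $X$ with a label in $Q$. Its top faces are the top faces $s$ of $X$ with $k$ labels whose sum lies in $R_{w(s)}$. The family is strongly explicit, and its degree is at most $D|Q|^k$, which gives (iv). Under the uniform measure on top faces, $s$ is distributed as in $X$, and any $k-1$ of the labels are jointly uniform and independent of $s$.

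Let $X''$ be $X$ with fully independent uniform labels. Such labels affect neither \eqref{eq:allcor} nor the hypotheses of Proposition~\ref{prop:transfer}, so $X''$ satisfies (i)--(iii). A triangle of $\F^rX'$ involves fewer than $k$ colors, so it is distributed as in $\F^rX''$. This gives (ii) and (iii). For the same reason, links of $X'$ with at least three colors have the same weighted graphs as in $X''$.

Finally consider a link with two colors, with random vertices $(v,q)$ and $(v',q')$. The pair $(v,v')$ is distributed as in the corresponding link of $X$. Given this pair, $q$ is uniform, and $q+q'$ is independently uniform on a translate of some $R_w$. Expand mean-zero functions $\phi(v,q)$ and $\phi'(v',q')$ in the characters of $Q$. Distinct characters contribute nothing to $\E[\phi\phi']$. Each character $\chi$ contributes at most $\lambda\|\phi_\chi\|\|\phi'_\chi\|$. This follows from \eqref{eq:allcor} if $\chi$ is trivial, and from the choice of $R_w$ otherwise. Cauchy--Schwarz gives (i).
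\end{proof}

\end{document}
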